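\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\aaa}{\mathbb A}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\CH}{\op{CH}}
\newcommand{\Cor}{\op{Cor}}
\newcommand{\Chow}{\op{Chow}}
\newcommand{\DM}{\op{DM}}
\newcommand{\pt}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newenvironment{proof}{\noindent{\it Proof}:}{\hfill$\square$\par\medskip}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{Isogeny invariance of motives of abelian varieties for all primes
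and nilpotence of zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an isogeny of degree $N$ between abelian varieties over any field, or between
abelian schemes over a smooth base, induces an isomorphism of Chow motives with coefficients in
$\zz[1/N]$. Over a general field, earlier results on $g$-dimensional varieties required inverting
all primes up to $2g+1$ as well. Consequently, two abelian varieties have the same $\ell$-local
motive if and only if they are related by an isogeny of degree prime to $\ell$. The proof rests on
an integral counterpart of a theorem of Bloch: every zero-cycle of degree zero on an abelian
variety is nilpotent for the Pontryagin product. Both the nilpotence and the isogeny invariance
extend to all smooth connected commutative algebraic groups.
\end{abstract}

\tableofcontents

\section{Introduction}
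\label{Intro}

Much of what is known about cycles on an abelian variety $A$ comes from the multiplication maps
$[n]:A\to A$. With rational coefficients their action is well understood. S.~Bloch \cite{Bl}
showed that the Pontryagin product of $g+1$ zero-cycles of degree zero vanishes, where
$g=\dim A$. A.~Beauville \cite{Be} decomposed the Chow groups into eigenspaces of $[n]^*$, and
C.~Deninger and J.~Murre \cite{DMu} decomposed the Chow motive of an abelian scheme. The case of
commutative algebraic groups is treated in \cite{AEH}. A basic consequence is that the rational
motive does not change under isogeny.

Rational coefficients erase torsion and divisibility, which are of primary interest over a
non-closed field. Since an isogeny of degree $N$ is an isomorphism on $\ell$-adic cohomology for
each $\ell\nmid N$, one is led to the following question.
\begin{quote}
{\it Does an isogeny of degree $N$ induce an isomorphism of Chow groups, and of Chow motives,
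after inverting $N$ only?}
\end{quote}
Several partial answers are known. Over an algebraically closed field the groups $\CH^*/\ell^c$
are invariant under isogenies of degree prime to $\ell$. This is used by B.~Totaro
(\cite[Lemma 3.2]{To}) to produce infinitely many cycles modulo $\ell$. Over a separably closed
field, B.~Kahn \cite{Ka} lifted the Deninger-Murre projectors to integral ones in \'etale Chow
groups. Over a perfect field, E.~Gazaki \cite{Ga1,Ga2} constructed a filtration on $\CH_0(A)$ such
that $[n]_*$ acts as $n^r$ on the $r$-th graded piece, but this filtration is a priori infinite.
The strongest general result we know is due to J.~Hasan, H.~Hassan, M.~Lin, M.~Manivel, L.~McBeath
and B.~Moonen \cite{HH}. For an abelian scheme over a smooth base of dimension $d$ (with a mild
assumption in positive characteristic) they obtain the Beauville decomposition after inverting
$(2g+d+1)!$. This answers the question for Chow groups at the primes $\ell>2g+d+1$. Smaller primes
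occur in the denominators of the Fourier transform and of the Riemann-Roch formula, and are not
reached by that method.

We show that the answer is positive for all primes, including the characteristic, over every field,
and for abelian schemes over every smooth quasi-projective base. An isogeny $A\to B$ of degree $N$
gives an isomorphism
$$
M(A)[1/N]\;\cong\;M(B)[1/N]
$$
(see Theorem \ref{ISO}). The same holds for Voevodsky motives of smooth connected commutative
groups. No prime divisor of $N$ can be left uninverted, and we get a classification: abelian
varieties have isomorphic motives with $\zz_{(\ell)}$- or $\ff_\ell$-coefficients exactly when there
is an isogeny of degree prime to $\ell$ between them (see Theorem \ref{crit}).

The difficulty is to control translations. Over an algebraically closed field a translation changes
a cycle by a divisible class, which is invisible modulo $\ell$. Over other fields it can act
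non-trivially modulo $\ell$. One would like to apply the nilpotence theorem of V.~Voevodsky
\cite{Voe1} and C.~Voisin \cite{Voi} on algebraically trivial cycles, but that theorem is false with
integer coefficients (Remark \ref{real}). We prove that nilpotence does hold integrally for the
Pontryagin product. For each zero-cycle $\alpha$ of degree zero,
$$
\alpha^{g^22^g}=0\quad\text{in }\CH_0(A)
$$
(see Theorems \ref{nil} and \ref{nilA}). It follows that the endomorphism $[n]$ of the integral motive
is a polynomial in $n$, and we invert $[N]$ by evaluating this polynomial at $1/N$.

The passage from rational to integral nilpotence is made by a non-additive operation. The maps
$\alpha\mapsto[\ell]_*\alpha$ and $\alpha\mapsto\alpha^\ell$ agree modulo $\ell$, and their difference
can be divided by $\ell$ canonically, even though $\CH_0(A)$ has torsion. Thus $\CH_0(A)$ is a
$\delta$-ring in the sense of A.~Joyal \cite{Joy}, and its torsion is nilpotent. The technique of
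dividing such a difference on torsion-free objects, and then extending the quotient, is used by
A.~Vishik for the Symmetric operations in Algebraic Cobordism (\cite[Theorem 7.1]{Vi}). Our
torsion-free objects are rings of finite correspondences. The closest earlier construction for the
Pontryagin product is that of B.~Moonen and A.~Polishchuk \cite{MP}, who defined divided powers of
cycles of positive dimension.

Section \ref{PR} recalls Pontryagin rings and fixes the categories of motives. The operation is
constructed in Section \ref{Op}, and the nilpotence theorems are proved in Section \ref{Nil}.
Section \ref{Mult} shows that $[n]$ is polynomial in $n$. Section \ref{Iso} contains the results on
isogenies and some consequences, among them a finite integral form of the Beauville filtration.

\section{Pontryagin rings and motives}
\label{PR}

\subsection{Finite correspondences}

Everywhere below, $k$ is an arbitrary field and $G$ is a smooth connected commutative algebraic
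group over $k$, with addition $\mu$. The letter $\ell$ denotes a prime, which may equal the
characteristic.

Let $T$ be a smooth connected variety over $k$. The group $\Cor(T,G)$ of {\it finite
correspondences} is freely generated by the integral closed subschemes of $T\times G$ which are
finite and surjective over $T$. See \cite[Lecture 1]{MVW} for their composition and tensor product.
The {\it Pontryagin product}
\begin{equation}
\label{pont}
a\cdot b=\mu\circ(a\otimes b)\circ\Delta_T
\end{equation}
makes $\Cor(T,G)$ a commutative ring without torsion. All products and powers of cycles on $G$ are
taken in this sense. The graph of $x\in G(T)$ is denoted $\pt{x}$, so that
$\pt{x}\cdot\pt{y}=\pt{x+y}$ and $\pt{0}=1$. The maps $[n]_*$ and the pull-backs along morphisms
$T'\to T$ are ring homomorphisms, and they commute with each other. For $T=\op{Spec}k$ we get the
ring $Z_0(G)$ of zero-cycles.

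Let $K=k(T)$, and let $K_s\subset\ov{K}$ be its separable and algebraic closures. Restriction to the
generic point and extension of scalars give inclusions of rings, compatible with $[n]_*$:
$$
\Cor(T,G)\subset Z_0(G_K)\subset Z_0(G_{K_s})\subset\zz[G(\ov{K})].
$$
Directly from the definitions:
\begin{itemize}
\item[$(a)$] $\Cor(T,G)$ is spanned by those closed points of $G_K$ whose closure is finite over $T$.
In particular, it is a direct summand of the group $Z_0(G_K)$.
\item[$(b)$] $Z_0(G_K)$ consists of the Galois invariants of $Z_0(G_{K_s})$.
\item[$(c)$] $Z_0(G_{K_s})$ is spanned by the elements $e(z)\pt{z}$, where $z\in G(\ov{K})$ and
$e(z)=[K_s(z):K_s]$.
\end{itemize}

For $w\in\Cor(T\times\aaa^1,G)$ let $w(0),w(1)\in\Cor(T,G)$ be its restrictions to $T\times0$ and
$T\times1$. The differences $w(1)-w(0)$ form an ideal stable under $[n]_*$.

\begin{defi}
Let $H(T,G)$ be the quotient of $\Cor(T,G)$ by this ideal, and let $H_0(G)=H(\op{Spec}k,G)$.
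\end{defi}

The ring $H_0(G)$ is the zeroth Suslin homology of $G$. For an abelian variety $A$, the description
of rational equivalence by families over $\pp^1$ (\cite[Proposition 1.6]{Fu}) gives
$H_0(A)=\CH_0(A)$. The kernel of $H_0(G)\to H_0(G_{\ov{k}})$ is torsion. Indeed, an element of the
kernel dies over a finite extension, and the push-forward shows that it is killed by the degree of
that extension.

\subsection{Motives}

Let $S$ be a smooth connected quasi-projective variety over $k$, and $\Lambda$ a commutative ring.
We write $\Chow(S,\Lambda)$ for the covariant category of Chow motives over $S$ (cf.\
\cite[\S1]{DMu}). For $X,Y$ smooth and projective over $S$, with $Y$ of relative dimension $r$,
$$
\op{Hom}(M(X),M(Y))=\CH^r(X\times_SY)\otimes\Lambda.
$$
A morphism $f$ acts through its graph, and ${}^tf$ is the transposed graph. Abelian schemes over $S$
are projective, since $S$ is normal. We always assume their relative dimension to be positive.

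For groups which are not proper we use the category $\DM(k)$ of effective geometric motives of
\cite{Voe2}. It is obtained from the homotopy category of bounded complexes of smooth varieties and
finite correspondences by killing the complexes $[X\times\aaa^1\to X]$ and the Zariski
Mayer-Vietoris complexes
\begin{equation}
\label{MV}
[\,U\cap V\to U\oplus V\to U\cup V\,],
\end{equation}
and then splitting idempotents. Tensoring the groups of morphisms with $\zz[1/N]$ gives
$\DM(k)[1/N]$.

\section{The operation $\theta$}
\label{Op}

\subsection{Construction}

Fix a prime $\ell$.

\begin{lem}
\label{div}
For each $a\in\Cor(T,G)$, the element $[\ell]_*a-a^\ell$ is divisible by $\ell$ in $\Cor(T,G)$.
\end{lem}

\begin{proof}
In the group ring $\zz[G(\ov{K})]$ the maps $a\mapsto[\ell]_*a$ and $a\mapsto a^\ell$ are additive
modulo $\ell$ and agree on the elements $\pt{z}$. So $\theta(a)=([\ell]_*a-a^\ell)/\ell$ is defined on
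this ring. It commutes with $\op{Aut}(\ov{K}/K)$. By $(a)$ and $(b)$, it is enough to show that
$\theta$ preserves the subring $Z_0(G_{K_s})$. We have
$$
\theta(a+b)=\theta(a)+\theta(b)-\sum_{i=1}^{\ell-1}\frac1\ell\binom{\ell}{i}a^ib^{\ell-i}.
$$
So, by $(c)$, we may take $a=n\pt{z}$, where the integer $n$ is divisible by $e(z)$. Then
$$
\theta(a)=\frac{n-n^\ell}{\ell}\,\pt{\ell z},
$$
and we must check that $e(\ell z)$ divides $(n-n^\ell)/\ell$.

Since $K_s(\ell z)\subset K_s(z)$, the number $e(\ell z)$ divides $e(z)$. This settles the case
$e(z)=1$. Otherwise $k$ has characteristic $p>0$ and $e(z)$ is a positive power of $p$. If
$\ell\neq p$, then $e(z)$ divides $n-n^\ell$ and is prime to $\ell$, so we are done.

Let $\ell=p$. The map $[p]$ factors through the relative Frobenius of $G$
(\cite[Exp.~VII$_{\rm A}$, 4.3]{SGA3}). Hence $K_s(pz)$ lies in the compositum $K_s\cdot K_s(z)^p$.
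This is a proper subfield of $K_s(z)$, because $K_s(z)/K_s$ is a non-trivial finite purely
inseparable extension. Therefore $e(pz)$ divides $e(z)/p$, which divides both $n/p$ and $n^p/p$.
\end{proof}

The ring $H(T,G)$ may have $\ell$-torsion, so divisibility alone does not single out a quotient in
it. The next statement provides one.

\begin{prop}
\label{theta}
The map $\theta(a)=([\ell]_*a-a^\ell)/\ell$ on $\Cor(T,G)$ descends to a map
$\theta:H(T,G)\to H(T,G)$. It satisfies
$$
\theta(0)=0,\qquad[\ell]_*\xi=\xi^\ell+\ell\,\theta(\xi),\qquad
\theta(\ell\xi)=[\ell]_*\xi-\ell^{\ell-1}\xi^\ell.
$$
\end{prop}

\begin{proof}
The rings of finite correspondences have no torsion. So Lemma \ref{div} defines $\theta$ on them
uniquely, it commutes with pull-backs, and the three identities hold there.

Let $a-b=w(1)-w(0)$ with $w\in\Cor(T\times\aaa^1,G)$. Put $v=b+w-w(0)$, where $b$ and $w(0)$ are
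pulled back from $T$. Then $v(0)=b$ and $v(1)=a$. Hence
$\theta(a)-\theta(b)=\theta(v)(1)-\theta(v)(0)$, which is zero in $H(T,G)$.
\end{proof}

\subsection{Torsion elements}

The following argument is standard for $\lambda$- and $\delta$-rings. The nilpotence of torsion in a
$\lambda$-ring goes back to G.~Segal, and for the first assertion compare \cite[Lemma 2.28]{BS}.
For $n=\prod\ell^{a_\ell}$ put $\nu(n)=1+\max_\ell a_\ell\,\ell^{a_\ell}$.

\begin{thm}
\label{tors}
Let $\xi\in H(T,G)$ and $n\xi=0$, where $n\geq1$. Then $[n]_*\xi=0$ and $\xi^{\nu(n)}=0$.
\end{thm}

\begin{proof}
If $\ell\xi=0$, then Proposition \ref{theta} gives
$$
0=\theta(\ell\xi)=[\ell]_*\xi-\ell^{\ell-1}\xi^\ell=[\ell]_*\xi.
$$
For $n=\ell n'$ we apply this to $n'\xi$ and find that $[\ell]_*\xi$ is killed by $n'$. Induction on
$n$ gives $[n]_*\xi=0$.

For the second assertion, write $\xi$ as the sum of its primary components. The product of two
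different components is zero, so we may assume $n=\ell^a$. Iterating the congruence
$[\ell]_*\eta\equiv\eta^\ell$, we get $\xi^{\ell^a}\equiv[\ell^a]_*\xi=0$ modulo $\ell$. Thus
$\xi^{a\ell^a}$ is divisible by $\ell^a$, and $\xi^{a\ell^a+1}=0$.
\end{proof}

\section{Zero-cycles of degree zero}
\label{Nil}

\begin{thm}
\label{nil}
Every element of degree zero in $H_0(G)$ is nilpotent.
\end{thm}

\begin{proof}
By Theorem \ref{tors}, it is enough to prove nilpotence in $H_0(G)\otimes\qq$. For this we use a
variant of the arguments of \cite{Voe1,Voi}. We may assume that $k$ is algebraically closed. The
elements of degree zero are then generated by the $\alpha=\pt{x}-1$ with $0\neq x\in G(k)$, and it
suffices to treat these.

The points $0$ and $x$ lie on an irreducible curve in $G$ (\cite[\S6]{Mum}). So there are a smooth
connected affine curve $C$, a morphism $\varphi:C\to G$, and points $c_0,c_1\in C(k)$ with
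$\varphi(c_0)=0$ and $\varphi(c_1)=x$. Let $\ov{C}$ be the smooth compactification. The curve
$\ov{C}\setminus\{c_1\}$ is affine, so it carries a regular function $h$ which vanishes at $c_0$ and
equals $1$ on $\ov{C}\setminus C$. It defines a finite map $h:\ov{C}\to\pp^1$ whose only point over
$\infty$ is $c_1$. Put
$$
T=\pp^1\setminus\{1\}\cong\aaa^1,\qquad D=h^{-1}(T)\subset C.
$$

Let $\pi:T'\to T$ be the normalization of $T$ in a normal closure of $k(D)/k(T)$, and let
$\sigma_1,\ldots,\sigma_m:T'\to D$ be all the morphisms over $T$. The group $\op{Aut}(T'/T)$ is
transitive on the fibres of $\pi$, and $\sigma_1$ is surjective. Hence, for each $t'\in T'(k)$, the
points $\sigma_i(t')$ exhaust the set $h^{-1}(\pi(t'))$. Define
$$
w'=\prod_{i=1}^m\big(\pt{\varphi\sigma_i}-1\big)\in\Cor(T',G),\qquad
w=w'\circ{}^t\pi\in\Cor(T,G).
$$
For $t\in T(k)$, the cycle $w(t)$ is the sum of the $w'(t')$ over the points $t'$ of the fibre
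$\pi^{-1}(t)$, counted with multiplicities. If $t=0$, some $\sigma_i(t')$ equals $c_0$, so
$w'(t')=0$. If $t=\infty$, all the $\sigma_i(t')$ equal $c_1$, so $w'(t')=\alpha^m$. Therefore
$\deg(\pi)\cdot\alpha^m=w(\infty)-w(0)$ is zero in $H_0(G)$.
\end{proof}

For abelian varieties the exponent depends on the dimension only. Put $m(g)=g^22^g$.

\begin{thm}
\label{nilA}
Let $A$ be an abelian variety of dimension $g\geq1$ over a field.
\begin{itemize}
\item[$(1)$] If $\alpha_0,\ldots,\alpha_g\in\CH_0(A)$ have degree zero, then $\alpha_0\cdots\alpha_g$ is
killed both by the integer $(g-1)!$ and by the map $[(g-1)!]_*$.
\item[$(2)$] If $\alpha\in\CH_0(A)$ has degree zero, then $\alpha^{m(g)}=0$.
\end{itemize}
\end{thm}

\begin{proof}
(1) We use the argument of Beauville, carried out in $K_0$. The map $\rho:\CH_0(A)\to K_0(A)$,
$P\mapsto[\mathcal O_P]$, sends the Pontryagin product to the convolution $\mu_*(-\boxtimes-)$. The
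Fourier-Mukai transform is an isomorphism $K_0(A)\to K_0(\hat A)$ which sends convolution to tensor
product (\cite{Muk}; see \cite[Chapter 27]{GW} for an arbitrary base). It sends $\mathcal O_P$ to a
vector bundle of rank $\deg P$. On the $g$-dimensional variety $\hat A$, a product of $g+1$ classes of
rank zero vanishes (\cite[Chapter V, \S3]{FL}). Hence $\rho(\alpha_0\cdots\alpha_g)=0$.

By Riemann-Roch without denominators (\cite{Jou}, \cite[\S15.3]{Fu}),
$$
c_g(\rho(\xi))=(-1)^{g-1}(g-1)!\,\xi\qquad\text{for all }\xi\in\CH_0(A).
$$
(For an inseparable closed point, spread it out together with $A$ to smooth varieties over the prime
field, and apply the formula there.) So $(g-1)!$ kills $\alpha_0\cdots\alpha_g$. By Theorem \ref{tors},
so does $[(g-1)!]_*$.

(2) By (1) and Theorem \ref{tors}, $\alpha^{(g+1)\nu}=0$ with $\nu=\nu((g-1)!)$. For $g=1$ the
exponent is $2=m(1)$. For $g\geq2$, the multiplicity $a$ of a prime $\ell$ in $(g-1)!$ is at most
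$(g-2)/(\ell-1)$. As $\ell\leq2^{\ell-1}$, we get $\ell^a\leq2^{g-2}$. Hence
$\nu\leq1+(g-2)2^{g-2}\leq(g-1)2^{g-2}$, and $(g+1)\nu\leq m(g)$.
\end{proof}

Part (2) concerns the powers of a single cycle. We do not claim that the ideal of cycles of degree
zero is nilpotent, nor that $m(g)$ is the best exponent.

\begin{rem}
\label{real}
{\rm The Pontryagin power cannot be replaced by the external one. Let $E$ be an elliptic curve over
$\rr$ with $E(\rr)$ disconnected, and let $x\in E(\rr)$ lie off the component of $0$. On a smooth
projective real variety, the parity of the number of real points of a zero-cycle on each connected
component is invariant under rational equivalence (\cite{CTI}). The cycle $(\pt{x}-1)^{\times r}$ has
exactly one point on each component of $E(\rr)^r$. So it is non-zero in $\CH_0(E^r)$ for every $r$.}
\end{rem}

\section{Multiplication by $n$}
\label{Mult}

\subsection{Multiplicative polynomial maps}

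\begin{defi}
A map $P$ from $\zz$ to an abelian group is {\it polynomial of degree less than $D$} if
$P(n)=\sum_{j<D}\binom nj\eps_j$ for all $n\in\zz$ and some elements $\eps_j$ of that group.
\end{defi}

The coefficients are determined by $P$:
\begin{equation}
\label{eps}
\eps_j=\sum_{i=0}^j(-1)^{j-i}\binom jiP(i),
\end{equation}
and the right-hand side vanishes for $j\geq D$. Applying this to each variable in turn, we see that the
coefficients of a finite sum $\sum\binom ar\binom bs\delta_{r,s}$ are also determined by its values on
$\zz^2$.

\begin{lem}
\label{poly}
Let $R$ be a ring, and let $P:\zz\to R$ be polynomial of degree less than $D$, with $P(1)=1$ and
$P(ab)=P(a)P(b)$.
\begin{itemize}
\item[$(1)$] Let $\Lambda$ be $\zz_\ell$ or a subring of $\qq$. The formula
$P(a)=\sum_j\eps_j\otimes\binom aj$ extends $P$ to a multiplicative map $\Lambda\to R\otimes\Lambda$. In
particular, $P(N)$ is invertible in $R\otimes\zz[1/N]$, with inverse $P(1/N)$.
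\item[$(2)$] $P(n)\eps_j-n^j\eps_j$ is an integral linear combination of the $\eps_r$ with $r>j$.
\item[$(3)$] If $n$ is divisible by $N\cdot D!$, then $P(n)-P(0)\in NR$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The polynomial $\binom Xj$ preserves $\zz_\ell$, by continuity. A subring of $\qq$ consists of the
rational numbers which lie in $\zz_\ell$ for all $\ell$ in some set of primes, so it is preserved too.
Thus the formula makes sense. The polynomial $\binom{XY}j$ takes integer values on $\zz^2$, so it is an
integral combination of the $\binom Xr\binom Ys$. Therefore
$$
P(ab)-P(a)P(b)=\sum_{r,s}\delta_{r,s}\otimes\binom ar\binom bs\qquad(a,b\in\Lambda),
$$
where the $\delta_{r,s}\in R$ do not depend on $a$, $b$ or $\Lambda$. The case $\Lambda=\zz$ shows that all
$\delta_{r,s}$ vanish.

(2) We have $\binom{nY}r=\sum_{j\leq r}c_{r,j}\binom Yj$, with integers $c_{r,j}$ and $c_{r,r}=n^r$.
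Comparing the coefficients of $\binom bj$ in $P(n)P(b)=P(nb)$, we get
$P(n)\eps_j=\sum_{r\geq j}c_{r,j}\eps_r$.

(3) For $0<j<D$, the number $\binom nj=\frac nj\binom{n-1}{j-1}$ is divisible by $N$.
\end{proof}

\subsection{Case of an abelian scheme}

\begin{prop}
\label{unip}
Let $T$ be a $k$-scheme of finite type and dimension $d$, and let $A\to T$ be an abelian scheme of
relative dimension $g$. Let $\tau$ be the automorphism of $\CH_*(A)$ given by translation by a section
$x\in A(T)$. Then $(\tau-1)^{(d+1)m(g)}=0$.
\end{prop}

\begin{proof}
Over a field, $\CH_*(A)$ is a module over the Pontryagin ring $\CH_0(A)$, and $\tau$ is multiplication
by $\pt{x}$. So $(\tau-1)^{m(g)}=0$ in this case, by Theorem \ref{nilA}.

In general, let $F_j\subset\CH_*(A)$ be generated by the subvarieties whose image in $T$ has dimension
at most $j$. Then $F_{-1}=0$ and $F_d=\CH_*(A)$. Let $V$ be a subvariety whose image $Z$ has
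dimension $j$, and let $\eta$ be the generic point of $Z$. By the case of a field, the class
$(\tau-1)^{m(g)}[V]\in\CH_*(A_Z)$ vanishes on the fibre $A_\eta$. Hence it vanishes over a dense open
subset $U\subset Z$. By the localization sequence it comes from $A_{Z\setminus U}$. Thus
$(\tau-1)^{m(g)}F_j\subset F_{j-1}$.
\end{proof}

\begin{thm}
\label{polA}
Let $A\to S$ be an abelian scheme of relative dimension $g$. The map $n\mapsto[n]$ from $\zz$ to the
endomorphism ring of $M(A)$ in $\Chow(S,\zz)$ is polynomial of degree less than
$D=(\dim S+g+1)\,m(g)$.
\end{thm}

\begin{proof}
View $A\times_SA$ as an abelian scheme over the first factor, and let $\tau$ be the translation by the
diagonal section. The class of the graph of $[n]$ is $\Gamma_n=\tau^n(\Gamma_0)$. By Proposition
\ref{unip}, $(\tau-1)^D=0$. So, for all $n\in\zz$, we have
$\Gamma_n=\sum_{j<D}\binom nj(\tau-1)^j(\Gamma_0)$.
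\end{proof}

\subsection{Case of a commutative group}

\begin{thm}
\label{polG}
The map $n\mapsto[n]$ from $\zz$ to the endomorphism ring of $M(G)$ in $\DM(k)$ is polynomial.
\end{thm}

\begin{proof}
Formula (\ref{pont}) makes $R(T)=\op{Hom}_{\DM(k)}(M(T),M(G))$ a commutative ring, and we have ring
homomorphisms $H(T,G)\to R(T)$ compatible with restriction. Put $y=\pt{\op{id}_G}-1\in H(G,G)$. Then
$[n]=(1+y)^n$ in $R(G)$, so it is enough to show that $y$ is nilpotent in $R(G)$.

The direct limit of the rings $H(V,G)$ over dense open $V\subset G$ is $H_0(G_{k(G)})$. By Theorem
\ref{nil}, $y^m|_V=0$ for some $m$ and $V$. Now $H(-,G)$ is a homotopy invariant presheaf with transfers
(\cite[Lecture 2]{MVW}). By a theorem of Voevodsky (\cite[Theorem 11.3]{MVW}), a section of such a
presheaf over a smooth variety which vanishes on a dense open subset vanishes on a Zariski
neighbourhood of each point. So $G$ is covered by finitely many open subsets $U_1,\ldots,U_s$ with
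$y^m|_{U_i}=0$.

Suppose that $W=U\cup V$ is an open cover, and that $a,b\in R(W)$ vanish on $U$ and on $V$ respectively.
Then $a$ factors through the complex $[U\to W]$, and $b$ through $[V\to W]$. Hence $a\cdot b$ factors
through the diagonal map
$$
M(W)\longrightarrow[\,U\times V\to(U\times W)\oplus(W\times V)\to W\times W\,].
$$
This map factors through the complex (\ref{MV}), by the diagonal embeddings of $U\cap V$, $U$, $V$ and
$W$. So $a\cdot b=0$. By induction on $i$, the element $y^{mi}$ vanishes in $R(U_1\cup\ldots\cup U_i)$.
Thus $y^{ms}=0$ in $R(G)$.
\end{proof}

\section{Isogeny invariance for all primes}
\label{Iso}

\subsection{The main results}

\begin{thm}
\label{ISO}
\begin{itemize}
\item[$(1)$] Let $S$ be a smooth connected quasi-projective variety over any field. Let $f:A\to B$ be an
isogeny of abelian schemes over $S$ whose kernel is killed by $N$ (for example, $N=\deg f$). Then
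$f:M(A)\to M(B)$ is an isomorphism in $\Chow(S,\zz[1/N])$, with inverse ${}^tf/\deg f$. In particular,
$f_*$ and $f^*$ are isomorphisms between $\CH^*(A)[1/N]$ and $\CH^*(B)[1/N]$.
\item[$(2)$] Let $f:G\to G'$ be an isogeny of smooth connected commutative groups over any field $k$,
whose kernel is killed by $N$. Then $f:M(G)\to M(G')$ is an isomorphism in $\DM(k)[1/N]$.
\end{itemize}
\end{thm}

\begin{proof}
(1) Since $B=A/\ker f$, there is a homomorphism $f':B\to A$ with $f'f=[N]_A$. As $f$ is an
epimorphism, also $ff'=[N]_B$. The map $n\mapsto[n]$ is multiplicative for composition, and is
polynomial by Theorem \ref{polA}. By Lemma \ref{poly}(1), both $[N]_A$ and $[N]_B$ are invertible in
$\Chow(S,\zz[1/N])$. Hence so is $f$. Finally, $f\circ{}^tf=\deg f$, and $\deg f$ divides a power of $N$.

(2) The same argument applies, with Theorem \ref{polG} in place of Theorem \ref{polA}.
\end{proof}

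The next result shows that the ring $\zz[1/\deg f]$ is the best possible, and classifies abelian
varieties by their $\ell$-local motives.

\begin{thm}
\label{crit}
Let $A$ and $B$ be abelian varieties over a field $k$, and let $\ell$ be any prime. The following are
equivalent:
\begin{itemize}
\item[$(1)$] there is an isogeny $A\to B$ of degree prime to $\ell$;
\item[$(2)$] $M(A)\cong M(B)$ in $\Chow(k,\zz_{(\ell)})$;
\item[$(3)$] $M(A)\cong M(B)$ in $\Chow(k,\ff_\ell)$.
\end{itemize}
Moreover, a given isogeny is an isomorphism in either category if and only if its degree is prime to
$\ell$.
\end{thm}

\begin{proof}
The implication $(1)\Rightarrow(2)$ follows from Theorem \ref{ISO}, and $(2)\Rightarrow(3)$ is clear.

Let $c:M(A)\to M(B)$ be an integral correspondence. Pull back the Poincar\'e bundle along
$c\otimes\op{id}_{\hat B}$. The result is a line bundle on $A\times\hat B$ which is trivial on
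$A\times0$. It defines a homomorphism $\hat c:\hat B\to\hat A$, given on $\ov{k}$-points by
$c^*:\op{Pic}^0(B_{\ov k})\to\op{Pic}^0(A_{\ov k})$. So $c\mapsto\hat c$ is an additive contravariant
functor, and it sends a homomorphism to its dual.

Assume (3), and lift an isomorphism and its inverse to integral correspondences $c$ and $c'$. Then both
$\hat c\,\hat c'$ and $\hat c'\hat c$ have the form $1+\ell u$, with $u$ an endomorphism. The kernel of
$1+\ell u$ has trivial scheme-theoretic intersection with the kernel of $[\ell]$. So it contains no
non-zero abelian subvariety over $\ov k$, hence is finite, and its order is prime to $\ell$. It follows
that $\hat c$ is an isogeny of degree prime to $\ell$. Its dual is an isogeny $A\to B$ of the same degree.
This proves (1). Taking for $c$ a given isogeny, we get the last assertion.
\end{proof}

\subsection{Some consequences}

A torsor is invisible to motives away from its period.

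\begin{cor}
\label{torsor}
Let $A$ be an abelian variety over $k$, and $X$ an $A$-torsor whose class in $H^1(k,A)$ is killed by $N$.
Then $M(X)\cong M(A)$ in $\Chow(k,\zz[1/N])$.
\end{cor}

\begin{proof}
Let $g=\dim A$, and let $\kappa\in\CH_0(A)$ be the class of the scheme $\ker[N]$. Both $\kappa$ and
$N^{2g}\pt{0}$ are sent by $[N]_*$ to $N^{2g}\pt{0}$. By Theorem \ref{ISO}, they are equal in
$\CH_0(A)[1/N]$.

By assumption, there is a morphism $\pi:X\to A$ with $\pi(a+x)=Na+\pi(x)$. It is finite and flat of
degree $N^{2g}$, so $\pi\circ{}^t\pi=N^{2g}$. The composite ${}^t\pi\circ\pi$ is the class of
$X\times_AX$, which is the pull-back of $\kappa$ under the smooth difference map $X\times X\to A$. The
pull-back of $\pt{0}$ is the diagonal. So ${}^t\pi\circ\pi=N^{2g}$ after inverting $N$.
\end{proof}

The decompositions of Beauville and of Deninger-Murre have the following counterparts at every prime.

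\begin{prop}
\label{weights}
Let $A\to S$ and $D$ be as in Theorem \ref{polA}.
\begin{itemize}
\item[$(1)$] There is a finite filtration
$$
\CH^*(A)=W^0\supset W^1\supset\ldots\supset W^D=0,
$$
respected by pull-backs along homomorphisms, such that each $[n]^*$ acts on $W^j/W^{j+1}$ as $n^j$.
\item[$(2)$] For each prime $\ell$ there is a canonical decomposition
$M(A)=\bigoplus_{j\in\zz/(\ell-1)}M_j$ in $\Chow(S,\zz_\ell)$. With coefficients in $\qq_\ell$, the motive
$M_j$ is the sum of the Deninger-Murre components of degrees $i\equiv j$ modulo $\ell-1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\eps_j$ be the coefficients of the polynomial map $P(n)=[n]$. By (\ref{eps}), they commute with
all homomorphisms.

(1) Put $W^j=\sum_{r\geq j}\eps_r^*\CH^*(A)$. Since $1=\eps_0+\eps_1$, the group $W^0$ is all of
$\CH^*(A)$. The action on the graded pieces is given by Lemma \ref{poly}(2).

(2) By Lemma \ref{poly}(1), the group of $(\ell-1)$-st roots of unity $\omega\in\zz_\ell$ acts on $M(A)$
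through $P$. Let $M_j$ be the image of the projector $\frac1{\ell-1}\sum_\omega\omega^{-j}P(\omega)$. By
\cite[Theorem 3.1]{DMu}, with rational coefficients $P(n)=\sum_in^i\pi_i$ for all integers $n$, where the
$\pi_i$ are the (transposed) Deninger-Murre projectors. Both sides are polynomial in $n$, so
$P(\omega)=\sum_i\omega^i\pi_i$. Hence our projector becomes $\sum_{i\equiv j}\pi_i$.
\end{proof}

Pull-back along $[n]$, for $n$ divisible enough, removes all torsion and makes all cycles divisible by a
given number.

\begin{prop}
\label{kill}
Let $A$ be an abelian variety of dimension $g$ over a field, $D=(g+1)m(g)$, and $i>0$. If $n$ is
divisible by $N\cdot D!$, then $[n]^*$ is zero on $\CH^i(A)/N$ and on the $N$-torsion of $\CH^i(A)$.
Consequently, the direct limit of $\CH^i(A)$ along the maps $[n]^*$, $n\geq1$, is $\CH^i(A)\otimes\qq$.
\end{prop}

\begin{proof}
By Theorem \ref{polA} and Lemma \ref{poly}(3), $[n]=[0]+Nu$ for an integral correspondence $u$. The map
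$[0]^*$ is zero in positive codimension, which gives the first assertion. So the direct limit is
divisible and torsion-free. It therefore agrees with the direct limit of the groups
$\CH^i(A)\otimes\qq$, on which all $[n]^*$ are bijective.
\end{proof}

Next, let $k$ be perfect. In \cite{Ga2} two filtrations on $\CH_0(A)$ are compared: the filtration
$\mathcal F^r(A)$ of \cite{Ga1}, defined through Somekawa $K$-groups, and the Pontryagin filtration
$\mathcal G^r(A)$. It is shown there that both are preserved by push-forwards along isogenies, and that
for a product of $g$ elliptic curves they agree, and vanish for $r>g$, after inverting $2$
(\cite[Proposition 1.1, Theorem 1.3 and \S2.1]{Ga2}). The agreement is extended in
\cite[Theorem 1.4]{Ga2} to self-dual varieties having an isogeny of a special form to such a product.
We can remove these restrictions, and obtain the vanishing too.

\begin{cor}
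\label{filt}
Let $f:A\to B$ be an isogeny of degree $N$ of $g$-dimensional abelian varieties over a perfect field.
After inverting $N$, the map $f_*$ identifies $\mathcal F^r(A)$ with $\mathcal F^r(B)$, and
$\mathcal G^r(A)$ with $\mathcal G^r(B)$. If $B$ is a product of elliptic curves, then
$\mathcal F^r(A)[1/2N]=\mathcal G^r(A)[1/2N]$ for all $r$, and these groups vanish for $r>g$.
\end{cor}

\begin{proof}
For $r=0$ this is Theorem \ref{ISO}. For $r>0$ both filtrations consist of cycles of degree zero. In the
notation of the proof of that theorem, the inverse of $f$ is $[N]_A^{-1}\circ f'$. By Lemma \ref{poly}(1)
and (\ref{eps}), it is a $\zz[1/N]$-linear combination of the maps $[i]\circ f'$ with $i\geq0$. For $i>0$
these are isogenies, and for $i=0$ the map kills the cycles of degree zero. So $f_*^{-1}$ preserves both
filtrations. The rest follows from the results of \cite{Ga2} quoted above.
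\end{proof}

Finally, the Mordell-Weil theorem lifts from $A(k)$ to the integral Chow group.

\begin{cor}
Let $A$ be an abelian variety over a finitely generated field $k$. The subgroup of $\CH_0(A)$ spanned by
the classes of the rational points is finitely generated.
\end{cor}

\begin{proof}
By the Mordell-Weil-N\'eron theorem, $A(k)$ has a finite set of generators $x_1,\ldots,x_s$. By Theorem
\ref{nilA}, for all integers $n_1,\ldots,n_s$,
$$
\pt{n_1x_1+\ldots+n_sx_s}=\prod_{i=1}^s\ \sum_{j<m(g)}\binom{n_i}{j}\big(\pt{x_i}-1\big)^j,
$$
where $g=\dim A$. So the subgroup is generated by the finitely many products
$\prod_i(\pt{x_i}-1)^{j_i}$ with $j_i<m(g)$.
\end{proof}

\end{document}
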